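\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{conj}[prop]{Conjecture}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cM}{\mathcal M}
\newcommand{\sd}{\mathsf d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Continuity of the Lipschitz--Killing curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53E20; Secondary: 53C23, 53C65}
\keywords{Intrinsic volume, curvature measure, Ricci flow, Lichnerowicz equation}

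\begin{abstract}
We prove that all Lipschitz--Killing curvature measures are H\"older continuous with respect to the Gromov--Hausdorff distance on non-collapsed manifolds with curvature operator bounded below. Hence they extend canonically to the limit spaces. This confirms the non-collapsed case of Alesker's conjectures on intrinsic volumes under a lower bound of the curvature operator.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In \cite{Al}, as part of a joint project with Petrunin, Alesker posed several conjectures on Weyl's intrinsic volumes. In the absence of collapse they predict the following.

\smallskip
\textit{The intrinsic volumes of closed $n$-manifolds with sectional curvature at least $-1$, diameter at most $D$ and volume at least $v$ are uniformly bounded. They converge along every Gromov--Hausdorff convergent sequence, and their limits depend only on the limit space.}
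\smallskip

The intrinsic volume $V_{n-2j}(M)$ is the total mass of the Lipschitz--Killing measure
\begin{equation}\label{LK}
K_j=\frac{1}{(2\pi)^j\,j!}\,\tr(\Rm^j)\,dv,\qquad 0\le 2j\le n,
\end{equation}
where $\Rm^j$ is the exterior power of the curvature tensor (cf.\ \cite{We} and Subsection 1.2). Thus $K_0$ is the volume, $K_1=\frac1{4\pi}R\,dv$, and for even $n$ the measure $K_{n/2}$ is the Gauss--Bonnet--Chern integrand. For $j=1$, Petrunin proved the uniform bound \cite{Pe}, and Lebedeva and Petrunin proved the convergence \cite{LP}.

\begin{theo}\label{LPtheo}
Suppose that complete $n$-manifolds with sectional curvature at least $-1$ converge without collapse to $X$. Then their scalar curvature measures converge weakly to a measure which depends only on $X$.
\end{theo}

See \cite{JL} for recent work on this limit measure. Lebedeva and Petrunin in fact obtain weak convergence of the curvature tensor. For $j\ge2$, however, $K_j$ is nonlinear in the curvature, so its convergence does not follow. Apart from the Euler characteristic, the convergence results for $j\geq 2$ that we know of need additional structure. Examples are Federer's theorem for convex hypersurfaces \cite{Fe} and the theorem of Cheeger, M\"uller and Schrader for fat piecewise flat approximations of a fixed smooth metric \cite{CMS}.

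In this paper we treat all $j$. Let $\cM=\cM(n,D,v)$, $n\ge2$, be the class of closed connected Riemannian $n$-manifolds with
\begin{equation}\label{class}
\Rm\ge-1,\qquad \operatorname{diam}\le D,\qquad \Vol\ge v,
\end{equation}
where the first inequality refers to the eigenvalues of the curvature operator. Our main result is as follows.

\begin{theo}\label{main}
There is a constant $C=C(n,D,v)$ with the following properties. For every $M\in\cM$ and $0\le 2j\le n$, the total variation of $K_j$ is at most $C$. If $M_1,M_2\in\cM$ are isometrically embedded in a metric space $(Z,d)$ at Hausdorff distance less than $\eps$, then
\begin{equation}\label{holder}
\Big|\int_{M_1}f\,dK_j-\int_{M_2}f\,dK_j\Big|\le C\eps^{\alpha},\qquad \alpha=\frac1{256\,n(n+1)},
\end{equation}
for every $1$-Lipschitz function $f:Z\to[-1,1]$. In particular,
$$|V_{n-2j}(M_1)-V_{n-2j}(M_2)|\le C\,d_{GH}(M_1,M_2)^\alpha .$$
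\end{theo}

As an application, we obtain curvature measures of all orders on singular spaces.

\begin{cor}\label{limit}
Every Gromov--Hausdorff limit $X$ of manifolds in $\cM$ carries finite signed measures $K_j$, determined by its metric, with the following property. Whenever $M_i\in\cM$ converge to $X$, the Lipschitz--Killing measures of $M_i$ converge weakly to those of $X$. If $n$ is even, then $K_{n/2}(X)=\chi(X)$.
\end{cor}

For $j\ge2$ the result seems to be new even when the limit is smooth.

\begin{cor}\label{smooth}
Suppose that closed $n$-manifolds with $\Rm\ge-1$ converge in the Gromov--Hausdorff sense to a closed Riemannian $n$-manifold $M$. Then their Lipschitz--Killing measures, including the Gauss--Bonnet--Chern integrands, converge weakly to those of $M$.
\end{cor}

Our hypothesis is stronger than a lower bound of the sectional curvature when $n\ge4$. So Theorem \ref{main} does not contain Theorem \ref{LPtheo}, although it gives a rate also for $j=1$. We do not settle Alesker's conjectures for the sectional curvature, nor their collapsed case. Remark \ref{complex} gives some evidence for the following intermediate statement.

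\begin{conj}
Theorem \ref{main} holds if $\Rm\ge -1$ is replaced by the same lower bound of the complex sectional curvature.
\end{conj}

To prove Theorem \ref{main}, we smooth both manifolds by the Ricci flow and compare the two flows. The comparison rests on the method which Zhao and Zhu \cite{ZZ} used for the rigidity of the Bryant soliton, building on Anderson--Chow \cite{AC} and Lai \cite{Lai}. They dominate solutions of the parabolic Lichnerowicz equation by the heat kernel with potential $2P$, where
\begin{equation}\label{P}
P=\sup_{h\ne0}\frac{R_{ikjl}h^{ij}h^{kl}}{|h|^2}
\end{equation}
and $h$ runs over the symmetric $2$-tensors. Since the flow loses volume at the rate $R$, their pinching condition $2P<R$ prevents the mass of this kernel from growing. We use their inequality, in the form $2P\le R+C$, near the initial time, where the curvature is of order $1/t$.

The proof has three steps.

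Step 1 (Sections 2 and 3). We show that $K_j$ changes by $O(t^{1/8})$ in time $t$, in the norm of \eqref{holder}. The main point is that $t^{3/4}\Ric$ is dominated by a multiple of the metric minus the Hessian of a Lipschitz function. This Hessian disappears after integration by parts.

Step 2 (Section 4). At the time $t_0=\eps^{1/8}$ we construct a diffeomorphism between the two flows which is an isometry up to a small power of $t_0$. Here we use the harmonic map heat flow, as in Lee--Tam \cite{LT}.

Step 3 (Section 5). The error in Step 2 is too large to compare $K_j$ at time $t_0$, where its density may be of order $t_0^{-j}$. So we carry the error to a much later time $t$. The curvature bound alone would allow it to grow by a factor $(t/t_0)^C$. The heat kernel method shows that it grows only by a constant factor.

Theorem \ref{main} and its corollaries are proved in Section 6.

\section{Preliminary}

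Throughout, $C$ and $c$ denote positive constants depending only on $n,D,v$, and $C_k$ may also depend on $k$. We write $\Box=\partial_t-\Delta_{g(t)}$, and $R_{ikik}$ is a sectional curvature.

\subsection{Ricci flow from $\cM$}

We use the following result of Bamler, Cabezas-Rivas and Wilking \cite[Theorem 1 and Proposition 3.1]{BCW}. For the volume bound see also \cite[Lemma 2.3]{ST}.

\begin{theo}\label{BCW}
There are $T\in(0,1]$ and $\kappa\ge1$, depending only on $n,D,v$, such that the Ricci flow $g(t)$ starting from any $(M,g)\in\cM$ exists on $[0,T]$ and satisfies
$$\Rm\ge-\kappa,\qquad |\Rm|\le C/t,\qquad \Vol(M,g(t))\ge c .$$
Moreover, the heat kernel $G$ of the operator $\Box-R$ satisfies
\begin{equation}\label{gauss}
G(x,t;y,s)\le \frac{C}{(t-s)^{n/2}}\exp\Big(-\frac{d_{g(s)}(x,y)^2}{C(t-s)}\Big),\qquad 0\le s<t\le T.
\end{equation}
\end{theo}

By Shi's estimates, the Cheeger--Gromov--Taylor estimate and Hamilton's distance estimate, it follows for $0\le s\le t\le T$ that
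\begin{gather}
|\nabla^k\Rm|\le C_kt^{-1-k/2},\qquad \operatorname{inj}(g(t))\ge c\sqrt t,\label{geom}\\
g(t)\le e^{C(t-s)}g(s),\qquad d_{g(t)}\ge d_{g(0)}-C\sqrt t.\label{dist}
\end{gather}

Let $\Rm(h)_{ij}=R_{ikjl}h^{kl}$. In orthonormal frames evolving by Uhlenbeck's trick, the parabolic Lichnerowicz equation $\partial_th=\Delta_Lh$ becomes
\begin{equation}\label{lich}
\Box h=2\Rm(h).
\end{equation}
It is solved by $\Ric$, and by $\nabla^2\phi$ whenever $\Box\phi=0$.

\begin{lem}\label{heat}
Let $\Box\phi=0$.

{\rm (i)} If $\phi(0)$ is $L$-Lipschitz, then
$$|\nabla\phi|\le L,\qquad |\nabla^2\phi|\le CLt^{-1/2},\qquad |\phi(t)-\phi(0)|\le CL\sqrt t.$$

{\rm (ii)} If $\phi>0$ and $\log\phi(0)$ is $r^{-1}$-Lipschitz, then for $t\le 2r^2$,
$$|\nabla^2\phi|\le \frac{C\phi}{r\sqrt t},\qquad |\log\phi(t)-\log\phi(0)|\le \frac{C\sqrt t}{r}.$$
\end{lem}

\begin{proof}
By approximation we may assume that $\phi(0)$ is smooth. We have $\Box|\nabla\phi|^2=-2|\nabla^2\phi|^2$, and \eqref{lich} gives $\Box|\nabla^2\phi|^2\le Ct^{-1}|\nabla^2\phi|^2$. Thus $|\nabla\phi|$ and $W=t|\nabla^2\phi|^2+C|\nabla\phi|^2$ are subsolutions of the heat equation. This gives the derivative bounds in (i). In (ii) it gives $|\nabla\phi|\le\phi/r$. Hence $e^{2t/r^2}\phi^2$ is a supersolution, and $W\le Cr^{-2}\phi^2$. The remaining bounds follow by integrating $\partial_t\phi=\Delta\phi$.
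\end{proof}

\subsection{Double forms}

A double form of type $(p,q)$ is a section of $\Lambda^pT^*M\otimes\Lambda^qT^*M$ (cf.\ \cite{Ku}). The product is the wedge product in each factor. Symmetric $2$-tensors have type $(1,1)$ and $\Rm$ has type $(2,2)$. The unit sphere has $\Rm=g^2/2$.

For $\omega$ of type $(p,p)$, let $\tr\omega$ be its trace as a bilinear form on $\Lambda^pTM$. We write $\omega\ge0$ if this form is symmetric and positive semi-definite. For $\omega$ of type $(n,n)$ we put $[\omega]=\tr\omega\,dv$. Then $[\omega g^{n-p}]=(n-p)!\,\tr\omega\,dv$ for $\omega$ of type $(p,p)$.

Let $\sd$ and $\sd'$ be the covariant exterior derivatives in the first and second factor. Both annihilate $g$ and, by the Bianchi identity, $\Rm$. For a function $u$ we have $\sd\sd'u=\nabla^2u$.

Along the flow of Theorem \ref{BCW} we set
\begin{equation}\label{mu}
S=\Rm+\frac\kappa2g^2\ge0,\qquad \mu_j=[S^jg^{n-2j}].
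\end{equation}
By the binomial formula, $K_j$ is a linear combination of $\mu_0,\dots,\mu_j$ with coefficients depending only on $n$, $j$ and $\kappa$. So it suffices to study the $\mu_j$.

\begin{lem}\label{forms}
{\rm (i)} Products of nonnegative double forms are nonnegative. In particular, $\mu_j\ge0$ and $|S^j|\,dv\le C\mu_j$.

{\rm (ii)} Let $u$ be Lipschitz and $\phi$ smooth, and let $\nabla^2u$ be the distributional Hessian. Then
\begin{gather}
\int[S^jg^{n-2j-1}\nabla^2u]=0\qquad(0\le 2j<n),\label{one}\\
\Big|\int[S^{j-1}g^{n-2j}\nabla^2u\,\nabla^2\phi]\Big|\le C\Lip(u)\Lip(\phi)\,(\mu_j+\mu_{j-1})(M)\qquad(2\le 2j\le n).\label{two}
\end{gather}
\end{lem}

\begin{proof}
A nonnegative double form is a sum of terms $\beta\otimes\beta$, and
$$(\beta\otimes\beta)(\gamma\otimes\gamma)=(\beta\wedge\gamma)\otimes(\beta\wedge\gamma).$$
The norm of such a form is bounded by its trace. This proves (i).

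Since $\sd S=\sd g=0$, integration by parts gives \eqref{one}. It also shows that the integral in \eqref{two} equals
$$\pm\int[S^{j-1}g^{n-2j}\,\sd'u\;\sd(\nabla^2\phi)].$$
By the Ricci identity, $\sd(\nabla^2\phi)=\pm\iota\Rm$, where $\iota$ is the contraction with $\nabla\phi$ in the second factor. As $\iota$ is an antiderivation,
$$S^{j-1}\iota\Rm=\frac1j\,\iota(S^j)-\frac\kappa2S^{j-1}\iota(g^2).$$
So the integrand is bounded by $C|\nabla u||\nabla\phi|(|S^j|+|S^{j-1}|)$, and (i) gives \eqref{two}.
\end{proof}

\begin{lem}\label{variation}
Let $m=n-2j$. For any smooth function $\phi$ on space-time,
\begin{equation}\label{var}
\begin{split}
\frac d{dt}\int\phi\,d\mu_j={}&\int\partial_t\phi\,d\mu_j-m\int\phi\,[S^jg^{m-1}\Ric]-j\kappa\int\phi\,[S^{j-1}g^{m+1}\Ric]\\
&+j\int[S^{j-1}g^m\Ric\,\nabla^2\phi].
\end{split}
\end{equation}
Terms with a zero coefficient are omitted.
\end{lem}

\begin{proof}
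Identify the second factor with a fixed Euclidean vector bundle by Uhlenbeck's trick. Then $g$ becomes the solder form, $\Rm$ becomes the curvature form, and the operation $[\,\cdot\,]$ does not depend on $t$. The solder form has time derivative $-\Ric$. By the first structure equation, the connection form has derivative $\sd'\Ric$. So the curvature form has derivative $\sd\sd'\Ric$, and
$$\partial_tS=\sd\sd'\Ric-\kappa\, g\Ric.$$
Now differentiate $[S^jg^m]$. In the term containing $\sd\sd'\Ric$, integrate by parts twice, using that $\sd$ and $\sd'$ annihilate $S^{j-1}g^m$.
\end{proof}

\section{Two Hessian estimates}

In this section we estimate the tensors $\Ric$ and $\nabla^2\phi$ which occur in \eqref{var}. The pointwise bound $|\Ric|\le C/t$ is not integrable in time, so we replace it by the following one. As in Hamilton's distance estimate, the proof uses the second variation of minimal geodesics.

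\begin{prop}\label{ricci}
There is a constant $C_0=C_0(n,D,v)$ with the following property. For each $t\in(0,T]$ there is a $C$-Lipschitz function $u$ on $(M,g(t))$ such that $H=C_0g-\nabla^2u$ is a tensor-valued measure and
\begin{equation}\label{RH}
-t^{-3/4}H\le\Ric\le t^{-3/4}H .
\end{equation}
\end{prop}

\begin{proof}
All quantities refer to $g(t)$. Let $p\in M$, let $x\neq p$ lie outside the cut locus of $p$, and put $\ell=d(x,p)$. Let $\gamma$ be the unit speed minimal geodesic from $x$ to $p$. Extend a unit vector $X\in T_xM$ by parallel transport along $\gamma$, and set
$$q(\sigma)=S(X,\gamma';X,\gamma')\ge0 .$$
The second variation of energy with the field $(1-\sigma/\ell)X$ gives
$$\tfrac12\nabla^2d_p^2(X,X)\le1+\kappa\ell^2-\ell\int_0^\ell(1-\sigma/\ell)^2q(\sigma)\,d\sigma .$$
Thus, for a suitable $C$, the tensor $H_p=Cg-\frac12\nabla^2d_p^2$ satisfies
\begin{equation}\label{Hp}
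H_p(X,X)\ge\frac\ell4\int_0^{\ell/2}q(\sigma)\,d\sigma .
\end{equation}
The function $d_p^2$ is semiconcave. So $H_p$ is a measure on $M$ with nonnegative singular part.

Fix $x$ and $X$, and put
$$a=t\big(\Ric(X,X)+(n-1)\kappa\big)\in[0,C].$$
The quadratic form $\xi\mapsto S(X,\xi;X,\xi)$ is nonnegative and has trace $a/t$. Hence it is at least $\frac a{nt}\langle\xi,\xi_0\rangle^2$ for some unit vector $\xi_0$. By Bishop's comparison theorem, the set of $p$ for which $\ell\le\eta$ or $|\langle\gamma'(0),\xi_0\rangle|\le\eta$ has volume at most $C\eta$. We fix $\eta=\eta(n,D,v)$ so that the remaining points fill at least half of the volume of $M$.

For these points $q(0)\ge ca/t$, while $|q'|\le Ct^{-3/2}$ by \eqref{geom}. Hence $q\ge ca/t$ on an interval $[0,ca\sqrt t]\subset[0,\eta/2]$. By \eqref{Hp} and the lower volume bound,
$$\int_MH_p(X,X)\,dv(p)\ge c_1a^2t^{-1/2},\qquad c_1=c_1(n,D,v)>0 .$$

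Let $u=\frac1{2c_1}\int_Md_p^2\,dv(p)$. By Fubini's theorem, for a suitable $C$ the measure $Cg-\nabla^2u$ has nonnegative singular part, and its density is at least $a^2t^{-1/2}$ on $(X,X)$. Since $a\le t^{1/4}+a^2t^{-1/4}$, we have
$$-(n-1)\kappa\le\Ric(X,X)\le\frac at\le t^{-3/4}\big(1+a^2t^{-1/2}\big).$$
So \eqref{RH} holds with $C_0=C+n\kappa$.
\end{proof}

Next we use a supersolution of the Lichnerowicz equation to keep test functions semiconcave.

\begin{lem}\label{concave}
Let $\Box\phi=0$, where $\phi(0)$ is smooth, $|\nabla\phi(0)|\le3$ and $\nabla^2\phi(0)\le Ag(0)$ for some $A\ge1$. Then $\nabla^2\phi(t)\le CAg(t)$ on $[0,T]$.
\end{lem}

\begin{proof}
For a large constant $L$, set
$$a(t)=2Ae^{L\sqrt t},\qquad b(t)=2\int_0^ta\le 2ta(t),\qquad N=ag+b\Ric-\nabla^2\phi .$$
Then $N(0)>0$. Since $\Rm(g)=\Ric$, equation \eqref{lich} gives
$$\Box N=2\Rm(N)+a'g .$$
By Theorem \ref{BCW} and Lemma \ref{heat}, $\tr N\le C(a+t^{-1/2})\le Cat^{-1/2}$. At a point where $N\ge0$, the bound of the sectional curvature gives $\Rm(N)\ge-\kappa(\tr N)g$. So at such a point
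$$\Box N\ge\Big(\frac L2-C\Big)at^{-1/2}g>0$$
if $L=L(n,D,v)$ is large. By the maximum principle, $N\ge0$ on $[0,T]$. The lemma follows because $|b\Ric|\le Ca$.
\end{proof}

\section{Curvature measures along the Ricci flow}

In this section we show that $\mu_j$ is H\"older continuous in time up to $t=0$, uniformly on $\cM$. The combination of positivity and integration by parts is modelled on the Chern--Levine--Nirenberg inequalities of pluripotential theory (cf.\ \cite{BT}).

Let $\omega\ge0$ be smooth of type $(n-1,n-1)$. By Lemma \ref{forms} and Proposition \ref{ricci},
\begin{equation}\label{dom}
\int\big|[\omega\Ric]\big|\le t^{-3/4}\int[\omega H].
\end{equation}
If $\omega=S^ig^{n-2i-1}$, then the right side equals $C_0t^{-3/4}\mu_i(M)$ by \eqref{one}. So the second and third terms on the right of \eqref{var} are bounded by
\begin{equation}\label{middle}
Ct^{-3/4}\sup|\phi|\sum_{i\le j}\mu_i(M).
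\end{equation}

\begin{prop}\label{mass}
We have $\mu_j(t)(M)\le C$ for all $t\in[0,T]$.
\end{prop}

\begin{proof}
Let $y(t)=\sum_{i\le j}\mu_i(t)(M)$. Taking $\phi=1$ in \eqref{var} and \eqref{middle}, we get $|y'|\le Ct^{-3/4}y$. Moreover $y(T)\le C$ by Theorem \ref{BCW}. Since $t^{-3/4}$ is integrable, the proposition follows.
\end{proof}

\begin{prop}\label{time}
Let $f:M\to[-1,1]$ be $1$-Lipschitz with respect to $g(0)$. Then
$$\Big|\int f\,d\mu_j(t)-\int f\,d\mu_j(0)\Big|\le Ct^{1/8},\qquad t\in[0,T].$$
\end{prop}

\begin{proof}
Let $\delta\in(0,1]$. The function
$$x\mapsto\min_y\Big(f(y)+\frac{d_{g(0)}(x,y)^2}{2\delta}\Big)$$
is $2$-Lipschitz and differs from $f$ by at most $\delta/2$. By the Hessian comparison theorem, its Hessian is at most $C\delta^{-1}g$ in the support sense. Smoothing it as in \cite{GW}, we get a smooth function $\phi_0$ with
$$|\phi_0-f|\le\delta,\qquad|\nabla\phi_0|\le3,\qquad\nabla^2\phi_0\le C\delta^{-1}g(0).$$
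Solve $\Box\phi=0$ with $\phi(0)=\phi_0$. By Lemma \ref{concave}, we can write $\nabla^2\phi=Ag-N$ with $A=C\delta^{-1}$ and $N\ge0$.

We estimate the right side of \eqref{var}. By Lemma \ref{heat} and Proposition \ref{mass}, the first term is $O(t^{-1/2})$. By \eqref{middle}, the next two are $O(t^{-3/4})$. For the last term, put $B=S^{j-1}g^{n-2j}$ and apply \eqref{dom} to $\omega=Bg$ and to $\omega=BN$. This gives
\begin{align*}
\Big|\int[B\Ric\nabla^2\phi]\Big|&\le t^{-3/4}\int[BH(Ag+N)]\\
&=t^{-3/4}\int\big[B(C_0g-\nabla^2u)(2Ag-\nabla^2\phi)\big]\\
&=t^{-3/4}\Big(2AC_0\,\mu_{j-1}(M)+\int[B\nabla^2u\,\nabla^2\phi]\Big),
\end{align*}
where we used \eqref{one} in the last line. By \eqref{two} and Proposition \ref{mass}, this is at most $C\delta^{-1}t^{-3/4}$. Integrating in time, we obtain
$$\Big|\int\phi(t)\,d\mu_j(t)-\int\phi_0\,d\mu_j(0)\Big|\le C\delta^{-1}t^{1/4}.$$
Since $|\phi(t)-f|\le\delta+C\sqrt t$, the choice $\delta=t^{1/8}$ finishes the proof.
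\end{proof}

\section{Almost isometries at a small time}

In this section and the next, $M_1,M_2\subset(Z,d)$ are as in Theorem \ref{main}, and $g_1(t),g_2(t)$ are their Ricci flows. We assume that $\eps$ is small in terms of $n,D,v$, and we put
$$r=\eps^{1/16},\qquad s=r^4=\eps^{1/4}.$$

We first construct an almost $1$-Lipschitz map. The embedding into $L^2$ used for this is familiar from the fibration theorems (cf.\ \cite{Ya}).

\begin{lem}\label{initial}
There is a smooth homotopy equivalence $F_0:M_1\to M_2$ such that
$$F_0^*g_2(s)\le(1+Cs)g_1(0),\qquad d(x,F_0(x))\le C\sqrt s .$$
\end{lem}

\begin{proof}
Equip $M_2$ with $g_2(s)$, which has bounded geometry at the scale $\sqrt s$ by \eqref{geom}. Let $\zeta$ be a smooth nonincreasing function which equals $1$ near $0$ and vanishes on $[1,\infty)$. Define
$$I:M_2\to L^2(M_2),\qquad I(y)=c_n\,s^{1-n/2}\,\zeta\big(d_{g_2(s)}(y,\cdot)/s\big),$$
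where $c_n$ is chosen so that the same formula gives an isometric immersion of $\mathbb R^n$. At the scale $s$, the metric is Euclidean up to an error $O(s)$. Hence $I$ induces the metric $(1+O(s))g_2(s)$, and
$$|\nabla^2I|\le C/s,\qquad |I(y)-I(y')|\ge c\min\{d_{g_2(s)}(y,y'),s\}.$$
So the nearest point projection $\pi$ onto $I(M_2)$ is smooth on the $cs$-neighborhood of $I(M_2)$. At distance $\sigma$ from $I(M_2)$ it satisfies $|d\pi|\le1+C\sigma/s$.

Choose a Borel map $\psi:M_1\to M_2$ with $d(x,\psi(x))<\eps=s^4$, and let $k=I\circ\psi$. By \eqref{dist},
$$|k(x)-k(x')|\le(1+Cs)\,d(x,x')+Cs^4 .$$
Hence, for every unit vector $w\in L^2(M_2)$, the function $\langle k,w\rangle$ differs by at most $Cs^4$ from a $(1+Cs)$-Lipschitz function.

Let $\bar k=e^{s^4\Delta}k$, where $\Delta$ is the Laplacian of $g_1(0)$. Since $\Ric(g_1(0))\ge-(n-1)$, the heat semigroup satisfies, for $\tau\le1$,
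$$\Lip(e^{\tau\Delta}\varphi)\le e^{C\tau}\Lip(\varphi),\qquad \Lip(e^{\tau\Delta}\varphi)\le C\tau^{-1/2}\sup|\varphi|,$$
and the mean distance under its kernel is at most $C\sqrt\tau$. It follows that $|d\bar k|\le1+Cs$ in the operator norm, and that $|\bar k-k|\le Cs^2$. Thus $F_0=I^{-1}\circ\pi\circ\bar k$ satisfies the first inequality. By \eqref{dist} it also satisfies the second.

Construct $F_0':M_2\to M_1$ in the same way. The compositions $F_0'\circ F_0$ and $F_0\circ F_0'$ move points by at most $C\sqrt s$ in the metrics $g_1(T)$ and $g_2(T)$. This is less than their injectivity radii. So both compositions are homotopic to the identity.
\end{proof}

To absorb the negative part of the curvature, we modify the target flow. For a large constant $a=a(n,D,v)$ and $t\in[0,r^2]$, put
$$\lambda(t)=e^{-a(t+s)},\qquad\tau(t)=s+\int_0^t\lambda^{-1},\qquad\tilde g(t)=\lambda(t)\,g_2(\tau(t)).$$
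Then $\lambda\ge\frac12$ and
\begin{equation}\label{tilde}
\partial_t\tilde g=-2\Ric(\tilde g)-a\tilde g,\qquad 0\le\tau(t)-t\le s+Cr^2t .
\end{equation}
The next lemma is a variant of the monotonicity found by Lee and Tam \cite{LT}.

\begin{lem}\label{hmhf}
The harmonic map heat flow $F_t:(M_1,g_1(t))\to(M_2,\tilde g(t))$ starting from $F_0$ exists on $[0,r^2]$ and satisfies
$$F_t^*\tilde g(t)\le g_1(t),\qquad|\nabla^kdF_t|\le C_kt^{-k/2},\qquad d(x,F_t(x))\le Cr .$$
\end{lem}

\begin{proof}
Let $B=F_t^*\tilde g$. If $a$ is large, then $B<g_1$ at $t=0$ by Lemma \ref{initial}. Suppose that $B\le g_1$ at some point, with eigenvalues $1=b_1\ge b_2\ge\dots\ge b_n$. Choose orthonormal bases with $dF(e_i)=\sqrt{b_i}\,\tilde e_i$. We use the Bochner formula (cf.\ \cite[Section 2]{LT}) and \eqref{tilde}. The terms containing $\Ric(g_1)$ cancel, and we get
\begin{align*}
\Box(g_1-B)(e_1,e_1)&=2|\nabla dF(e_1,\cdot)|^2-2\sum_{i\ge2}b_i\tilde R_{1i1i}+2\widetilde{\Ric}_{11}+a\\
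&\ge2\sum_{i\ge2}(1-b_i)\tilde R_{1i1i}+a\ \ge\ a-4(n-1)\kappa>0 .
\end{align*}
So $B\le g_1$ is preserved, and the flow exists on the whole interval.

Both metrics have bounded geometry at the scale $\sqrt t$. Hence the derivative bounds follow from the usual interior estimates (cf.\ \cite[Section 3]{LT}). In particular $|\partial_tF|\le Ct^{-1/2}$. Together with \eqref{dist}, this gives the last inequality.
\end{proof}

By symmetry there is a similar flow $F_t':M_2\to M_1$. We now show by a localized volume comparison that neither map can contract much anywhere.

\begin{prop}\label{almost}
The map $F=F_{r^2}$ is a diffeomorphism. At time $r^2$ it satisfies
$$r^k\big|\nabla^k(F^*g_2-g_1)\big|\le C\theta\quad(0\le k\le3),\qquad\text{where }\ \theta=r^{1/(2n+2)} .$$
\end{prop}

\begin{proof}
Fix $p\in M_1$. Let $\phi_i$ solve the heat equation on $(M_i,g_i(t))$ with initial value $e^{-d(p,\cdot)/r}$, and let
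$$m_i(t)=\int_{M_i}\phi_i\,dv_{g_i(t)} .$$
By Lemma \ref{heat}(ii), \eqref{dist} and Bishop's theorem, $m_i\le Cr^n$ on $[0,2r^2]$. Hence also $|m_i'|=|\int R\phi_i\,dv|\le Cr^n/t$.

The function $\tilde\phi(t)=\phi_2(\tau(t))$ solves the heat equation of $\tilde g(t)$. By \eqref{tilde}, for $t\le r^2$,
\begin{equation}\label{m}
\Big|\int_{M_2}\tilde\phi\,dv_{\tilde g(t)}-m_2(t)\Big|\le C\beta(t),\qquad\beta(t)=r^n\big(r+\min\{1,s/t\}\big).
\end{equation}

Let $b_i\in[0,1]$ be the eigenvalues of $F_t^*\tilde g$, and let $J=\prod\sqrt{b_i}$ be the Jacobian. Note that $1-b_i\le2(1-J)$. Put
$$U=\tilde\phi\circ F_t-\phi_1,\qquad E(t)=\int_{M_1}(\tilde\phi\circ F_t)(1-J)\,dv_{g_1(t)} .$$
Since $F_t$ is a harmonic map heat flow, Lemma \ref{heat}(ii) gives
$$|\Box U|=\Big|\sum_i(1-b_i)\,\tilde\nabla^2\tilde\phi(\tilde e_i,\tilde e_i)\Big|\le\frac C{r\sqrt t}\,(\tilde\phi\circ F_t)(1-J).$$
By Lemmas \ref{heat} and \ref{initial}, at $t=0$ we have $|U|\le C\frac{\sqrt s}r\phi_1=Cr\phi_1$. As $R\ge-C$, it follows that
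\begin{equation}\label{U}
\int_{M_1}|U|\,dv_{g_1(t)}\le Cr^{n+1}+\frac Cr\int_0^t\sigma^{-1/2}E(\sigma)\,d\sigma .
\end{equation}

The map $F_t$ is a homotopy equivalence of closed manifolds, so it is onto. By the area formula,
$$\int_{M_2}\tilde\phi\,dv_{\tilde g(t)}\le\int_{M_1}(\tilde\phi\circ F_t)J\,dv_{g_1(t)}\le m_1(t)+\int_{M_1}|U|\,dv_{g_1(t)}-E(t).$$
Combining this with \eqref{m} and \eqref{U}, we get
$$E(t)+m_2(t)-m_1(t)\le C\beta(t)+\frac Cr\int_0^t\sigma^{-1/2}E(\sigma)\,d\sigma .$$

The same argument applies to $F_t'$, with the same functions $\phi_1,\phi_2$. It gives this inequality for the corresponding quantity $E'\ge0$, with $m_1$ and $m_2$ interchanged. When we add the two inequalities, the $m_i$ cancel. Since $\sqrt s/r=r$, Gronwall's lemma yields
$$E(r^2)+E'(r^2)\le C\beta(r^2)+\frac Cr\int_0^{r^2}\sigma^{-1/2}\beta(\sigma)\,d\sigma\le Cr^{n+1}.$$

From now on $t=r^2$. On the $g_1(t)$-ball $B(p,r)$ we have $\tilde\phi\circ F\ge c$. So the function $w=\sum(1-b_i)\ge0$ satisfies
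$$\int_{B(p,r)}w\,dv\le Cr^{n+1},\qquad|\nabla w|\le C/r .$$
Hence $w(p)^{n+1}\le Cr$. As $p$ is arbitrary, $|F^*\tilde g-g_1|\le C\theta^2$ on $M_1$. Thus $F$ is a covering map, and since it is a homotopy equivalence it is a diffeomorphism.

By \eqref{tilde} and \eqref{geom}, $|\tilde g-g_2|\le Cr^2$. So $|F^*g_2-g_1|\le C\theta^2$. Moreover $r^k|\nabla^k(F^*g_2-g_1)|\le C_k$ for all $k$, by Lemma \ref{hmhf} and \eqref{geom}. The proposition follows by interpolation.
\end{proof}

\section{Heat kernel estimate for the Lichnerowicz equation}

In this section we show that the error $\theta$ is not amplified after the time $r^2$. We begin with the form of the pinching condition of \cite{ZZ} which holds in our situation.

\begin{lem}\label{pinch}
Along the flow of Theorem \ref{BCW}, the function \eqref{P} satisfies $2P\le R+C$.
\end{lem}

\begin{proof}
Let $h$ be diagonal with eigenvalues $h_i$. Since $R_{ikik}+\kappa\ge0$ for $i\ne k$, and $2h_ih_k\le|h|^2$, we have
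\begin{align*}
\langle\Rm(h),h\rangle&=2\sum_{i<k}(R_{ikik}+\kappa)h_ih_k+\kappa\big(|h|^2-(\tr h)^2\big)\\
&\le\tfrac12\big(R+n(n-1)\kappa\big)|h|^2+\kappa|h|^2 .\qedhere
\end{align*}
\end{proof}

\begin{lem}\label{linear}
Suppose that $\partial_th=\Delta_Lh+Q$ on $[t_0,t]\subset[0,T]$. Then
$$\sup_M|h(t)|\le C\sup_M|h(t_0)|+C\int_{t_0}^t\sup_M|Q(\sigma)|\,d\sigma .$$
\end{lem}

\begin{proof}
By \eqref{lich}, Kato's inequality and Lemma \ref{pinch}, we have in the weak sense
$$\Box|h|\le2P|h|+|Q|\le(R+C)|h|+|Q| .$$
The maximum principle gives
$$e^{-C}|h|(x,t)\le\int_MG(x,t;y,t_0)|h|\,dv_{g(t_0)}(y)+\int_{t_0}^t\!\int_MG(x,t;y,\sigma)|Q|\,dv_{g(\sigma)}(y)\,d\sigma .$$
By \eqref{gauss} and Bishop's theorem, $\int_MG(x,t;y,\sigma)\,dv_{g(\sigma)}(y)\le C$. The lemma follows.
\end{proof}

\begin{prop}\label{stable}
For each $t\in[r^2,T]$ there is a diffeomorphism $\Phi_t:M_1\to M_2$ such that
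$$t^{k/2}\big|\nabla^k(\Phi_t^*g_2(t)-g_1(t))\big|\le C\theta\quad(0\le k\le2),\qquad d(x,\Phi_t(x))\le C\sqrt t .$$
\end{prop}

\begin{proof}
Let $g_1(t)+h(t)$ be the Ricci--DeTurck flow with background $g_1(t)$ which equals $F^*g_2(r^2)$ at time $r^2$. As long as it exists,
$$g_1(t)+h(t)=\Phi_t^*g_2(t),$$
where the $\Phi_t$ are diffeomorphisms and $\Phi_{r^2}=F$. As long as $|h|\le c$, we have $|\partial_t\Phi_t|\le C|\nabla h|$ and (cf.\ \cite[Appendix A]{BK})
$$\partial_th=\Delta_Lh+Q,\qquad|Q|\le C\big(|h||\nabla^2h|+|\nabla h|^2+|\Rm||h|^2\big).$$

Put $\Theta(t)=\theta+\sup_{M_1\times[r^2,t]}|h|$, and suppose that $\Theta(t)\le c$. We apply the local derivative estimates for the Ricci--DeTurck flow at the scale $\sqrt t$. For $t\le 2r^2$ we also use the initial bounds of Proposition \ref{almost}. This gives
\begin{equation}\label{der}
t^{k/2}|\nabla^kh(t)|\le C\Theta(t),\qquad 0\le k\le2 .
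\end{equation}
Hence $|Q|\le C\Theta^2/t$. By Lemma \ref{linear},
$$\Theta(t)\le C\theta+C\,\Theta(t)^2\log(1/r^2).$$
Since $\theta$ is a positive power of $r$, the quantity $\theta\log(1/r)$ is small. By continuity, $\Theta\le C\theta$ as long as the solution exists. So the solution exists up to time $T$, and \eqref{der} is the first assertion.

Finally, $|\partial_t\Phi_t|\le Ct^{-1/2}$. The second assertion follows from \eqref{dist} and Lemma \ref{hmhf}.
\end{proof}

\begin{rem}
Uniqueness of the Ricci flow from singular initial data has been proved by Flower, Lee and Schulze \cite{FLS} under nonnegative sectional curvature, and in \cite{Fl,FLS} under further assumptions on the initial space. Stability under $L^\infty$ perturbations of the initial metric, for almost weakly PIC1 curvature, is due to Chan, Lavoyer and Lee \cite{CLL}, and Proposition \ref{stable} is close to it in spirit. We have included Sections 4 and 5 because we need a polynomial rate on all of $\cM$.
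\end{rem}

\section{Proof of the main theorem and corollaries}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{mu} and Proposition \ref{mass}, the total variation of $K_j$ is bounded. It therefore suffices to prove \eqref{holder} for small $\eps$, and with $\mu_j$ in place of $K_j$. Denote these measures on $(M_i,g_i(t))$ by $\mu_j^i(t)$.

Let $t\in[r^2,T]$. By Proposition \ref{stable}, the curvature tensors of $\Phi_t^*g_2(t)$ and $g_1(t)$ differ by at most $C\theta/t$. Both are bounded by $C/t$. Hence
$$\big|\Phi_t^*\mu_j^2(t)-\mu_j^1(t)\big|\le C\theta\,t^{-n/2}\,dv_{g_1(t)} .$$
Moreover, $|f\circ\Phi_t-f|\le C\sqrt t$. Using Proposition \ref{mass}, we obtain
$$\Big|\int f\,d\mu_j^1(t)-\int f\,d\mu_j^2(t)\Big|\le C\big(\theta\,t^{-n/2}+\sqrt t\big).$$
Applying Proposition \ref{time} to both flows, we get
$$\Big|\int f\,d\mu_j^1(0)-\int f\,d\mu_j^2(0)\Big|\le C\big(\theta\,t^{-n/2}+t^{1/8}\big).$$
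Take $t=\theta^{1/n}$, which lies in $[r^2,T]$ for small $\eps$. Then the right side is at most $C\theta^{1/(8n)}$. Since $\theta=\eps^{1/(32(n+1))}$, this is $C\eps^\alpha$. The estimate for $V_{n-2j}$ is the case $f=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
Realize the convergence $M_i\to X$ as Hausdorff convergence in a compact metric space $Z$. By Theorem \ref{main}, the measures $K_j$ of $M_i$ have bounded total variation, and their integrals against any Lipschitz function on $Z$ form a Cauchy sequence. So they converge weakly to a finite signed measure supported on $X$.

Given a second sequence converging to $X$, glue the two ambient spaces along $X$ and interlace the sequences. The same argument shows that the two limits agree.

For even $n$, the Gauss--Bonnet--Chern theorem gives $K_{n/2}(X)=\lim\chi(M_i)$. By Perelman's stability theorem \cite{Ka}, $M_i$ is homeomorphic to $X$ for large $i$. So this limit is $\chi(X)$.
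\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
Since $\dim M=n$, the diameters and volumes converge to those of $M$. Multiply all metrics by a fixed large constant; this multiplies each $K_j$ by a constant. Then $M$ and all but finitely many members of the sequence lie in one class $\cM(n,D,v)$, and Theorem \ref{main} applies.
\end{proof}

\begin{rem}\label{complex}
For $j\le2$, Theorem \ref{main} also holds under a lower bound of the complex sectional curvature. Indeed, by \cite[Theorem 2]{BCW}, Theorem \ref{BCW} holds for this curvature condition. Then $S$ has nonnegative sectional curvature, which is all that Sections 2, 4 and 5 require.

By Milnor's argument \cite{Ch}, $S^2$ is also nonnegative on decomposable multivectors. This replaces Lemma \ref{forms}{\rm(i)} for $j\le2$, for two reasons. First, we multiply $S^j$ only by nonnegative symmetric $2$-tensors, which are sums of squares of $1$-forms. Second, $S^j$ satisfies the first Bianchi identity, so it is determined by its values on decomposable multivectors \cite{Ku}; when these are nonnegative, its norm is bounded by a multiple of its trace.
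\end{rem}

\end{document}
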